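\documentclass[11pt, reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fy}{\mathfrak{y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{assu}[thm]{Assumption}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{A converse theorem for covers and inner forms of $\GL(n)$}
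\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the cusp forms on $\GL(n)$ over a division algebra, and on any of its metaplectic covers, by the functional equations of their Rankin--Selberg convolutions. No Euler product and no uniqueness of Whittaker models is assumed. Twists by cusp forms of rank at most $n/2$ suffice.
\end{abstract}

\subjclass[2020]{11F66, 11F70, 11F30, 11F37}
\keywords{Converse theorem, metaplectic group, division algebra, functional equation, Voronoi formula, Whittaker function}

\maketitle

\section{Introduction}

Hecke and Weil \cite{Weil} showed that a modular form can be recognized from the functional equations of its Dirichlet series. The extension of this principle to $\GL(n)$ is due to Jacquet--Langlands \cite{JL}, Jacquet--Piatetski-Shapiro--Shalika \cite{JPSS3} and Cogdell--Piatetski-Shapiro \cite{CPS1, CPS2}. It lies behind many of the known cases of functoriality; see, e.g., \cite{CKPSS, KS}.

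\subsection{Beyond uniqueness}

Weil's theorem applies to Dirichlet series with arbitrary coefficients. The theorems of \cite{CPS1, CPS2} take an \emph{Euler product} as their input, and they rest on a local theory built from the uniqueness of Whittaker models.

Two natural families of groups retain the Fourier expansion of $\GL(n)$ but lose this uniqueness. They are the \emph{metaplectic covers} \cite{KP, BD} and the \emph{inner forms} $\GL_n(D)$. The Fourier coefficients of a cusp form on such a group are in general not determined by local data. Its Rankin--Selberg convolutions still have functional equations, but they have no Euler products; cf.\ \cite{BH}. One asks whether these functional equations characterize cusp forms. As far as we know, this has been answered only in low rank, or for the exceptional representations whose Whittaker model happens to be unique (Sect.~\ref{related}).

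In this article we give an affirmative answer for every rank, every division algebra and every cover.

\subsection{Set-up}

Let $k$ be a number field with adele ring $\A$, and let $\psi$ be a non-trivial character of $\A/k$. Let $D$ be a central division algebra over $k$, possibly $k$ itself, and put $D_{\A}:=D\otimes_k\A$. Write $G_n$ for the $k$-group $\GL_n(D)$ and $N_n$ for its subgroup of upper unipotent matrices. We denote by $\trd$ the reduced trace and by $\nu$ the adelic absolute value of the reduced norm. Set
\[
\psi_n(u) \ := \ \psi\big(\trd(u_{12}+\cdots+u_{n-1,n})\big) \qquad (u\in N_n(\A)).
\]
For a $k$-group $H$ put $[H]:=H(k)\backslash H(\A)$. If $H$ is unipotent, $[H]$ is given volume one.

Fix $n\ge 2$ and a topological central extension
\[
1\longrightarrow \mu \longrightarrow \tG_n\longrightarrow G_n(\A)\longrightarrow 1
\]
by a finite subgroup $\mu\subset\C^\times$, possibly trivial, together with a splitting over $G_n(k)$. Unipotent subgroups lift canonically (Sect.~\ref{facts}). A function $f$ is \emph{genuine} if $f(\epsilon g)=\epsilon f(g)$ for $\epsilon\in\mu$, and \emph{anti-genuine} if $\overline f$ is genuine. For $m<n$, we place $G_m$ in the upper left corner of $G_n$ and let $\tG_m$ be the preimage of $G_m(\A)$. Cusp forms on $\tG_m$ are taken to be invariant under the positive real scalars. For $m=1$, every automorphic form is cuspidal.

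The following function plays the role of a sequence of Fourier coefficients of polynomial growth.

\begin{assu}\label{assu}
The function $W:\tG_n\to\C$ is continuous and genuine, and:
\begin{enumerate}
\item\label{equiv} $W(\delta u g)=\psi_n(u)W(g)$ for all $u\in N_n(\A)$ and all scalar matrices $\delta\in D^\times$;
\item\label{gauge} for each compact $C\subset G_n(\A)$, there are $c\ge0$ and a Schwartz--Bruhat function $\Phi\ge 0$ on $D_\A$ such that
\[
|W|(tg)\ \le\ \prod_{i=1}^{n-1}\Phi(y_i)\,\nu(y_i)^{-c}, \qquad y_i:=t_{i+1}^{-1}t_i,
\]
for all $g\in C$ and $t=\diag(t_1,\dots,t_n)\in G_n(\A)$.
\end{enumerate}
\end{assu}

The Fourier series of $W$ is
\begin{align}\label{Udef}
U(g)\ :=\ \sum_{\gamma\in N_{n-1}(k)\backslash G_{n-1}(k)} W(\gamma g).
\end{align}
For $0\le m\le n-1$, put
\[
w_m:=\begin{pmatrix} & I_{n-m}\\ I_m & \end{pmatrix}\in G_n(k), \qquad
X_m:=\left\{\begin{pmatrix} I_m&0&*\\ &1&0\\ &&I_{n-m-1}\end{pmatrix}\right\}.
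\]
Let $m\ge1$ and $g\in\tG_n$. Let $\varphi$ be an anti-genuine cusp form on $\tG_m$, and put $W_\varphi(h):=\int_{[N_m]}\varphi(uh)\psi_m(u)\,du$. The Rankin--Selberg convolution and its dual are
\begin{align}
Z(s;g,\varphi)\ &:=\ \int_{N_m(\A)\backslash G_m(\A)} W(hg)\,W_\varphi(h)\,\nu(h)^s\,dh &&(\re s\gg 0),\label{Zdef}\\
Z^\vee(s;g,\varphi)\ &:=\ \int_{N_m(\A)\backslash G_m(\A)}\int_{X_m(\A)} W(w_mxhg)\,dx\ W_\varphi(h)\,\nu(h)^s\,dh &&(\re s\ll 0).\label{Zdual}
\end{align}
Absolute convergence of (\ref{Udef})--(\ref{Zdual}) is checked in Lem.~\ref{conv}. The functional equation in rank $m$ is the following condition.

\medskip
\noindent $(\mathrm{FE}_m)$ \emph{For all $g$ and $\varphi$, the functions $Z(s;g,\varphi)$ and $Z^\vee(s;g,\varphi)$ continue to the same entire function, which is bounded on vertical strips.}

\subsection{Main results}

Both theorems are stated under Assumption \ref{assu}.

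\subsubsection{Summation formulae}

The first theorem shows that cuspidal twists alone are equivalent to a full Voronoi formula. Nothing is assumed about twists by Eisenstein series.

\begin{thm}\label{Vorthm}
Let $1\le r\le n-1$. Then $(\mathrm{FE}_m)$ holds for all $1\le m\le r$ if and only if
\begin{align}\label{Vor}
\sum_{\gamma\in N_m(k)\backslash G_m(k)}W(\gamma g)\ =\ \sum_{\gamma\in N_m(k)\backslash G_m(k)}\ \int_{X_m(\A)}W(w_mx\gamma g)\,dx
\end{align}
for all $1\le m\le r$ and $g\in \tG_n$.
\end{thm}

\subsubsection{The converse theorem}

Half of these formulae already force automorphy.

\begin{thm}\label{mainthm}
The following are equivalent.
\begin{enumerate}
\item\label{half} $(\mathrm{FE}_m)$ holds for $1\le m\le n/2$.
\item\label{all} $(\mathrm{FE}_m)$ holds for $1\le m\le n-1$.
\item\label{inv} $U$ is left invariant under $G_n(k)$.
\item\label{coeff} There is a continuous cuspidal function $\phi$ on $G_n(k)\backslash\tG_n$ with $W(g)=\int_{[N_n]}\phi(ug)\overline{\psi_n(u)}\,du$.
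\end{enumerate}
When they hold, $\phi=U$, and this function has moderate growth.
\end{thm}

For example, cusp forms on $\GL_3(D)$ are characterized by their twists by automorphic forms on $D^\times$. On a cover of $\GL(4)$ or $\GL(5)$, one needs only twists of ranks one and two.

\subsection{Sketch of argument}

To each line $L\subset D^n$ we attach a Fourier series $V_L$ with $V_{\gamma L}(g)=V_L(\gamma^{-1}g)$ for $\gamma\in G_n(k)$. Automorphy means that $V_L$ does not depend on $L$. We therefore study the difference $V_L-V_{L'}$, which is invariant under the pointwise stabilizer of the plane $L+L'$.

\subsubsection{Algebraic ingredients}
The Fourier coefficients of such a function are indexed by endomorphisms $\eta$ of $D^n$. Iterating $\eta$ on the plane produces two chains of vectors, of lengths $q\le p$ with $p+q=n$. Repeated Fourier inversion shows that the $\eta$-coefficient vanishes as soon as (\ref{Vor}) is known for $m\le q$ (Prop.~\ref{exchange}). The bound in Thm.~\ref{mainthm} is the inequality $q\le n/2$.

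\subsubsection{Eisenstein series}
Spectral inversion on $\tG_m$ requires all automorphic twists. In \cite{CPS1,CPS2}, the non-cuspidal ones are handled by factoring their $L$-functions into cuspidal ones. No such factorization is available here. We show instead that the difference of the two sides of (\ref{Vor}) is \emph{cuspidal} on $\tG_m$, provided the formulae of lower rank hold. The reason is that its constant terms only involve those $\eta$ with $q<m$ (Sect.~\ref{step3}). As a result, the proof uses neither the continuous spectrum nor any local representation theory.

\subsection{Comments on the assumptions}

Assumption \ref{assu} holds for the Whittaker coefficient of any cusp form whose derivatives are bounded. Part (\ref{gauge}), with $c=0$, follows from smoothness and integration by parts along the simple root groups.

Suppose that $D=k$, that the cover is trivial, and that $W$ lies in the Whittaker model of $\Pi=\otimes\Pi_v$. Then (\ref{Zdef}) is the integral of \cite{JPSS} for $L(s+\frac{n-m}{2},\Pi\times\tau)$, where $\varphi\in\tau$. The condition $(\mathrm{FE}_m)$ is what \cite{CPS1,CPS2} deduce from their hypothesis that these $L$-functions are ``nice''. They need $m\le n-2$ when $n\ge3$. Our range $m\le n/2$ is the one conjectured by Jacquet in that setting; see \cite{CPS2}.

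We do not allow poles or restrictions on the ramification of the twists. We also do not claim that $n/2$ is best possible for every cover and every $D$.

\subsection{Related works}\label{related}

Maass \cite{Maass} proved a converse theorem for hyperbolic space. Muto--Narita--Pitale \cite{MNP} applied it to $\GL_2$ over a quaternion algebra. In general rank, the Jacquet--Langlands correspondence \cite{Bad, BR} says which abstract representations of $G_n(\A)$ are automorphic. It does not say which of their many Whittaker functionals is the Fourier coefficient, and this is what Thm.~\ref{mainthm} decides. For covers, converse theorems were used to construct cusp forms with a unique Whittaker model by Patterson--Piatetski-Shapiro \cite{PPS} on $\GL(3)$ and by Wang \cite{Wang} on $\GL(4)$; see also Suzuki \cite{Suz}.

Several ideas in the proof are borrowed. The use of two Fourier series, and the identities of Lem.~\ref{Pm}, come from \cite{JPSS3, CPS1, CPS2}. The passage from a Voronoi formula to a converse theorem appears in Miller--Schmid \cite{MS}. Prop.~\ref{krylov} extends the expansion of Piatetski-Shapiro and Shalika \cite{Sha} from a line to a subspace. The two chains are the normal form of Brunovsk\'y \cite{Bru} in control theory. The exchange of roots is that of Ginzburg--Rallis--Soudry \cite{GRS}, organized by a moving grading as in Gomez--Gourevitch--Sahi \cite{GGS}. For the split group, converse theorems with the bound $n/2$ are due to Nien \cite{Nien} over finite fields, and to Chai \cite{Chai} and Jacquet--Liu \cite{JLiu} over $p$-adic fields.

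\section{Preliminaries}

\subsection{Automorphic functions on covers}\label{facts}

We use the following facts from \cite[Chap.~I and Appendix I]{MW}, which is written for finite central covers. Here $\|\cdot\|$ is a height on $G_m(\A)$.

\begin{enumerate}
\item[(A)] The cover splits continuously over $H(\A)$ for each unipotent $k$-subgroup $H$. The groups $H(\A)$ and $H(k)$ are divisible, so they have no non-trivial homomorphism to $\mu$. Hence the splitting is unique, and it is compatible with subgroups, with conjugation and with the splitting over $G_n(k)$.
\item[(B)] The positive real scalars of $G_m(\A)$ lift to a central subgroup $\{z_t\}_{t>0}$ of $\tG_m$, normalized by $\nu(z_t)=t$. The group $\tG_m$ is the direct product of this subgroup and $\tG_m^1:=\ker\nu$. The quotient $G_m(k)\backslash \tG_m^1$ has finite volume, and it is compact for $m=1$.
\item[(C)] There is $B>0$ such that, for each compact $\omega\subset G_m(\A)$, the fibres of $h\omega\to[G_m]$ have $O_\omega(\|h\|^B)$ elements.
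\item[(D)] A smooth cuspidal function on $G_m(k)\backslash\tG_m^1$ is bounded if all its derivatives are $O(\|h\|^B)$ for a single $B$. Cusp forms are bounded, and they span a dense subspace of the cuspidal part of $L^2$.
\end{enumerate}

\begin{lemma}\label{L1}
Let $f$ be a continuous, integrable, genuine and cuspidal function on $G_m(k)\backslash \tG_m^1$. Suppose $\int f(hh_0)\varphi(h)\,dh=0$ for all $h_0\in\tG_m^1$ and all anti-genuine cusp forms $\varphi$. Then $f=0$.
\end{lemma}

\begin{proof}
For $\alpha\in C_c^\infty(\tG_m^1)$, put $f_\alpha(h):=\int f(hh_0)\alpha(h_0)\,dh_0$. By (C), all derivatives of $f_\alpha$ are $O(\|h\|^B)$. By (D), $f_\alpha$ is bounded, so it lies in the cuspidal part of $L^2$. It is orthogonal to every cusp form, and hence is zero. Now let $\alpha$ run through an approximate identity.
\end{proof}

\subsection{Convergence}

For compact $C\subset G_n(\A)$, let $W_C(x)$ be the supremum of $|W|(zxg)$ over $g\in C$ and over the positive real scalars $z$ of $G_n(\A)$. This function is left invariant under $N_n(\A)$, and $W_C(t)$ obeys the bound of Assumption \ref{assu}.(\ref{gauge}).

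\begin{lemma}\label{conv}
Let $1\le m\le n-1$. For each compact $C$ and all large $\sigma$, the integrals
\begin{align}\label{twoint}
\int_{N_m(\A)\backslash G_m(\A)}W_C(h)\,\nu(h)^\sigma\,dh, \qquad
\int_{N_m(\A)\backslash G_m(\A)}\int_{X_m(\A)}W_C(w_mxh)\,dx\ \nu(h)^{-\sigma}\,dh
\end{align}
are finite. The series $U(g)$ and $\sum_{\gamma\in N_{n-1}(k)\backslash G_{n-1}(k)}W(\diag(1,\gamma)g)$ converge absolutely and locally uniformly, and $U$ has moderate growth.
\end{lemma}

\begin{proof}
We use three standard facts. The zeta integral $\int_{D_\A^\times}\Phi(y)\nu(y)^b\,d^\times y$ converges for large $b$. The function $\Phi(y)\nu(y)^b$ is bounded for each $b\ge0$. Intertwining integrals converge for sufficiently dominant parameters \cite[II.1.6]{MW}. Compact factors in Iwasawa decompositions will be absorbed into $C$.

In the first integral, apply the Iwasawa decomposition and take $y_1,\dots,y_m$ as variables. We have $\nu(h)=\prod_{i\le m}\nu(y_i)^i$, and the modulus character is a fixed monomial in the $\nu(y_i)$. So the integral is bounded by a product of convergent zeta integrals.

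In the second integral, replace $x$ by $hxh^{-1}$. This only shifts $\sigma$. Put $l:=n-m-1$. The element $w_mxw_m^{-1}$ is lower unipotent in the lower right copy of $G_{n-1}$. Its Iwasawa decomposition for the parabolic subgroup of type $(1,\dots,1,m)$ has Levi component
\[
\diag(t_1,\dots,t_{l+1},b),\qquad t_1=1,\quad b\in G_m(\A).
\]
Taking norms gives $\mathsf h(x):=\nu(b)=\prod_{i\le l}\nu(y_i)^{l+1-i}$. Since $w_mhw_m^{-1}=\diag(I_{l+1},h)$, the integrand is at most
\[
W_{C'}\big(\diag(t_1,\dots,t_{l+1},hb)\big)\,\nu(h)^{-\sigma}
\]
for a compact $C'$. Replace $h$ by $hb^{-1}$, and let $\diag(t_{l+2},\dots,t_n)$ be the diagonal part of the new variable. The factor $\nu(h)^{-\sigma}$ becomes $\prod_{i<n}\nu(y_i)^{(n-i)\sigma}$. The integrals over $y_{l+1},\dots,y_{n-1}$ converge as before, and they leave
\[
\ll\ \prod_{i\le l}\Phi(y_i)\,\nu(y_i)^{(n-i)\sigma-c}\ \ll_A\ \mathsf h(x)^{-A}
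\]
for every $A>0$. Finally, $\int_{X_m(\A)}\mathsf h(x)^{-A}\,dx$ is an intertwining integral on $G_{n-1}$, so it is finite for large $A$.

Let $\omega$ be a compact neighbourhood of $1$ in $G_{n-1}(\A)$. For $h'\in\omega$ we have $W_C(\gamma h)\le W_{\omega^{-1}C}(\gamma hh')$. Sum over $\gamma$ and integrate over $h'$. By (C) and the first integral with $m=n-1$, the sum $\sum_\gamma W_C(\gamma h)$ is bounded by a constant times a power of $\|h\|$. This proves the convergence of $U$. It also proves moderate growth. Indeed, by the Iwasawa decomposition and (B), each element of $G_n(\A)$ has the form $\delta zuhg$. Here $\delta\in D^\times$ is a scalar matrix, $z$ is a positive scalar, $u$ is a unipotent matrix supported on the last column, $h\in G_{n-1}(\A)$, and $g$ lies in a fixed compact set. The convergence of the other series follows in the same way from the second integral with $m=n-1$.
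\end{proof}

\subsection{Fourier coefficients}

Let $E:=D^n$ be the right $D$-vector space of columns, with basis $e_1,\dots,e_n$, and let $E_i$ be the span of $e_1,\dots,e_i$. Subspaces and dimensions in $E$ are taken over $D$. Orthogonal complements in $M_n(D)=\operatorname{End}_D(E)$ refer to the non-degenerate $k$-bilinear form $\trd(XY)$.

Let $\fh\subset M_n(D)$ be a nilpotent associative $k$-subalgebra, and let $\xi\in(\fh^2)^\perp$. Then $H:=1+\fh$ is a unipotent group, and $\psi_\xi(1+X):=\psi(\trd(\xi X))$ is a character of $[H]$. For a continuous left $H(k)$-invariant function $f$ on $\tG_n$, put
\[
f[\fh,\xi](g)\ :=\ \int_{[H]}f(hg)\,\overline{\psi_\xi(h)}\,dh.
\]
This depends only on $\xi+\fh^\perp$. If $\fh'$ is an ideal of $\fh$ and $f[\fh',\xi]$ vanishes identically, then so does $f[\fh,\xi]$. If two characters $\psi_\xi$ and $\psi_{\xi'}$ agree on the adelic points of $1+(\fh\cap\fh')$, then $\xi-\xi'\in \fh^\perp+\fh'^{\perp}$, and so
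\begin{align}\label{meet}
(\xi+\fh^\perp)\cap(\xi'+\fh'^{\perp})\ \neq\ \emptyset .
\end{align}

The \emph{nilradical} of a flag of subspaces consists of the endomorphisms that map each member, and $E$ itself, into the preceding member. Its orthogonal complement is the stabilizer of the flag. We write $\fn_A$ for the nilradical of $0\subset A\subset E$.

For $0\le m\le n-1$, let $\fy_m$ consist of the strictly upper triangular matrices whose first $m+1$ columns vanish, and put $Y_m:=1+\fy_m$. Let $\xi_m$ send $e_j$ to $e_{j+1}$ for $m<j<n$ and kill the other basis vectors. Put
\[
\PP_mf\ :=\ f[\fy_m,\xi_m].
\]
Thus $\PP_0f$ is the Whittaker coefficient of $f$, and $\PP_{n-1}f=f$. The condition $\eta\in\xi_m+\fy_m^\perp$ means that
\begin{align}\label{etacond}
\eta E_m\subset E_{m+1}\qquad\text{and}\qquad \eta e_j\in e_{j+1}+E_j\quad (m<j<n).
\end{align}

\subsection{Series over flags}

A \emph{pinned flag} is a complete flag in $E$ together with isomorphisms between its consecutive graded pieces. A basis $v_i=\gamma e_i$, with $\gamma\in G_n(k)$, defines a pinned flag $\bv$: its members are $E_i(\bv):=\gamma E_i$, and its pinning is $v_i\mapsto v_{i+1}$. This identifies the set of pinned flags with $G_n(k)/D^\times N_n(k)$. By Assumption \ref{assu}.(\ref{equiv}), the function $W_\bv(g):=W(\gamma^{-1}g)$ depends only on $\bv$. We have
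\[
U=\sum_{E_{n-1}(\bv)=E_{n-1}}W_\bv, \qquad\text{and we define}\qquad V_L:=\sum_{E_1(\bv)=L}W_\bv
\]
for each line $L$. Then
\begin{align}\label{Vequiv}
V_{\gamma L}(g)\ =\ V_L(\gamma^{-1}g)\qquad(\gamma\in G_n(k)).
\end{align}
We abbreviate $V_{e_jD}$ to $V_j$. The series $V_1$ is the second one in Lem.~\ref{conv}, so every $V_L$ converges absolutely and locally uniformly.

Let $f$ be $U$ or $V_L$, and suppose that $H(k)$ preserves $E_{n-1}$ or $L$ respectively. Grouping the flags into $H(k)$-orbits gives
\begin{align}\label{unfold}
f[\fh,\xi](g)\ =\ \sum_{\bv \bmod H(k)}\ \int_{H_\bv(k)\backslash H(\A)}W_\bv(hg)\,\overline{\psi_\xi(h)}\,dh, \qquad H_\bv:=H\cap\gamma N_n\gamma^{-1}.
\end{align}
Here we used that $D^\times$ has no non-trivial unipotent elements. A term of (\ref{unfold}) vanishes unless $\psi_\xi$ agrees on $H_\bv(\A)$ with the character of $W_\bv$. By (\ref{meet}), a non-zero term therefore yields an element $\eta\in\xi+\fh^\perp$ with
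\begin{align}\label{adapted}
\eta v_i\ \in\ v_{i+1}+E_i(\bv)\qquad(1\le i<n).
\end{align}

\begin{lemma}\label{cusp}
Let $0\ne A\subsetneq E$. If $L\subset A$, then $V_L[\fn_A,0]=0$. If $A\subset E_{n-1}$, then $U[\fn_A,0]=0$.
\end{lemma}

\begin{proof}
An element $\eta\in\fn_A^\perp$ preserves $A$. If it satisfies (\ref{adapted}), then $E_1(\bv)$ generates $E$ under $\eta$, and every non-zero vector has an $\eta$-iterate outside $E_{n-1}(\bv)$. So in either case all terms of (\ref{unfold}) vanish.
\end{proof}

\begin{lemma}\label{Pm}
For $0\le m\le n-1$, the left side of (\ref{Vor}) is $\PP_mU(g)$ and the right side is $\PP_mV_{m+1}(g)$. In particular, $\PP_0U=\PP_0V_1=W$.
\end{lemma}

\begin{proof}
Consider a non-zero term of (\ref{unfold}), and take $\eta$ satisfying (\ref{etacond}) and (\ref{adapted}).

First let $f=U$. For $m\le j\le n-2$, we have $E_j=E_{j+1}\cap\eta^{-1}E_{j+1}$, and the same relation holds for the $E_j(\bv)$. Descending from $j=n-1$, we find that $E_j(\bv)=E_j$ for $j\ge m$. The pinning above $E_m$ is induced by $\eta$, so it is the standard one. Hence $\bv$ comes from a unique element of $G_m(k)/N_m(k)$. Each such $W_\bv$ already transforms by $\psi_{\xi_m}$ under $Y_m(\A)$. The first formula follows.

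Now let $f=V_{m+1}$. We may take $v_i=\eta^{i-1}e_{m+1}$. By (\ref{etacond}), we have $v_i\in e_{m+i}+E_{m+i-1}$ for $2\le i\le n-m$. After acting by $Y_m(k)$, we may assume that $v_i=e_{m+i}$ for $i\le n-m$. The remaining $v_i$ can then be chosen in $E_m$ without changing $\bv$. So $\bv$ is defined by $\gamma w_m^{-1}$ with $\gamma\in G_m(k)/N_m(k)$.

Write $Y_m=N'X_m$, where $N'\cong N_{n-m}$ is the lower right block. An element of $Y_m(k)$ taking one of these flags to another preserves the span of $e_{m+1},\dots,e_n$. It therefore lies in $N'(k)$, which fixes all of them. Thus the flags lie in distinct orbits and have stabilizer $N'$, on which the two characters agree. The term of $\gamma$ in (\ref{unfold}) is
\[
\int_{X_m(\A)}W(w_m\gamma^{-1}xg)\,dx\ =\ \int_{X_m(\A)}W(w_mx\gamma^{-1}g)\,dx. \qedhere
\]
\end{proof}

We shall work with the following strengthening of (\ref{Vor}). It makes sense because $Y_m$ fixes $E_{m+1}$ pointwise.

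\medskip
\noindent $(\mathrm S_m)$ \emph{For every line $L\subset E_{m+1}$, we have $\PP_mV_L=\PP_mU$.}
\medskip

\noindent By Lem.~\ref{Pm}, $(\mathrm S_0)$ always holds.

\section{Expansion along the stabilizer of a subspace}

Fix a non-zero subspace $K\subset E$, and let $R\subset G_n$ be its pointwise stabilizer. For $\eta\in M_n(D)$, define
\[
K_0:=0,\qquad K_1:=K,\qquad K_{i+1}:=K_i+\eta K_i\quad(i\ge1).
\]
Let $p\ge1$ be the least index with $K_{p+1}=K_p$. For $0\le i\le p$, put
\[
\fn_i\ :=\ \{X:\ XE\subset K_i,\ \ XK_j\subset K_{j-1}\ \text{ for } 1\le j\le i\}.
\]
Then $1+\fn_i\subset R$, and $\fn_i^\perp$ is the stabilizer of $K_1,\dots,K_i$. For $X\in\fn_i^2$ the product $\eta X$ is nilpotent, so $\psi_\eta$ is a character of $1+\fn_i$. Changing $\eta$ by an element of $\fn_i^\perp$ does not change $K_1,\dots,K_{i+1}$. For a continuous left $R(k)$-invariant function $f$, put
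\[
f_\eta\ :=\ f[\fn_p,\eta].
\]

\begin{prop}\label{krylov}
Suppose $H=1+\fh\subset R$ and $f[\fh,\xi]\ne0$. Then $f_\eta\neq0$ for some $\eta\in\xi+\fh^\perp$.
\end{prop}

\begin{proof}
Right convolution commutes with taking Fourier coefficients, so we may assume that $f$ is smooth. Given $\eta$ and $i\le p$, let $H_i$ be the subgroup of $H$ that preserves $K_1,\dots,K_i$ and fixes the coset $\eta+\fn_i^\perp$ under conjugation. Put
\[
I_i^\eta(g)\ :=\ \int_{[H_i]}f[\fn_i,\eta](hg)\,\overline{\psi_\xi(h)}\,dh.
\]
By hypothesis, $I_0^\eta\ne0$ for every $\eta$.

Suppose $I_i^\eta\neq0$ and $i<p$. The group $H_i$ preserves $K_{i+1}$, so it normalizes $\fn_{i+1}$. Since $\fn_{i+1}^2\subset\fn_i$, Fourier expansion on the compact abelian group $[\fn_{i+1}/\fn_i]$ gives
\[
f[\fn_i,\eta]\ =\ \sum_{\eta'\in(\eta+\fn_i^\perp)/\fn_{i+1}^\perp}f[\fn_{i+1},\eta'].
\]
As $f$ is smooth, the series converges absolutely and locally uniformly. Its terms are permuted by $H_i(k)$. The stabilizer of the term $\eta'$ is the group $H_{i+1}(k)$ attached to $\eta'$. Unfolding, we obtain
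\[
I_i^\eta(g)\ =\ \sum_{\eta'\bmod H_i(k)}\ \int_{H_{i+1}(\A)\backslash H_i(\A)}I_{i+1}^{\eta'}(hg)\,\overline{\psi_\xi(h)}\,dh.
\]
Hence $I_{i+1}^{\eta'}\ne0$ for some $\eta'$.

After at most $n$ steps we reach an $\eta$ with $I_p^\eta\ne0$. In particular $f_\eta\neq0$. The group $1+(\fh\cap\fn_p)$ is normal in $H_p$. Integrating over it first shows that $\psi_\xi$ and $\psi_\eta$ agree on it. By (\ref{meet}), we may move $\eta$ into $\xi+\fh^\perp$ by adding an element of $\fn_p^\perp$. This changes neither the flag nor $f_\eta$.
\end{proof}

From now on, let $K=L+L'$ for two distinct lines $L$ and $L'$. Then $f:=V_L-V_{L'}$ is left invariant under $R(k)$. The map $\eta$ induces surjections $K_i/K_{i-1}\to K_{i+1}/K_i$. So the dimensions of these quotients are $2,\dots,2,1,\dots,1$. Let $q=q(\eta)$ be the number of $2$'s. Then
\begin{align}\label{qbound}
\dim K_q=2q,\qquad 1\le q\le n/2 .
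\end{align}

\begin{prop}\label{exchange}
If $(\mathrm S_q)$ holds for $q=q(\eta)$, then $(V_L-V_{L'})_\eta=0$.
\end{prop}

\begin{proof}
Suppose first that $K_p\ne E$. Then $\eta$ preserves $K_p$, so $\psi_\eta$ is trivial on the ideal $\fn_{K_p}$ of $\fn_p$. By Lem.~\ref{cusp}, $f_\eta=0$. We may therefore assume that $K_p=E$, so that $p+q=n$ and $q\le p$.

Choose $b_1\ne0$ in the kernel of $\eta^q:K\to K_{q+1}/K_q$, and choose $a_1\in K\setminus b_1D$. Put $a_i:=\eta^{i-1}a_1$ for $i\le p$ and $b_j:=\eta^{j-1}b_1$ for $j\le q$. These vectors form a basis of $E$, and $K_i$ is spanned by those of index at most $i$. By (\ref{Vequiv}), we may conjugate and assume that
\[
(b_1,\dots,b_q,a_1,\dots,a_p)\ =\ (e_1,\dots,e_n).
\]
We have $\eta b_q\in K_q$ and $\eta a_p\in K_p$. After changing $\eta$ by an element of $\fn_p^\perp$, we may also assume that $\eta a_p=\eta b_q=0$.

For basis vectors $u$ and $v$, let $\fg(u,v)\cong D$ be the space of matrices supported in row $u$ and column $v$. For $t\in\frac12\Z$, give $a_i$ the degree $i+t$ and $b_j$ the degree $j$. Give $\fg(u,v)$ the \emph{weight} $\deg v-\deg u$. Weights add under multiplication. The functional $X\mapsto\trd(\eta X)$ only sees the spaces $\fg(a_i,a_{i+1})$ and $\fg(b_j,b_{j+1})$, which have weight one for every $t$.

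Let $\fj_t$ be the sum of the $\fg(u,v)$ of weight at least one with $v\notin\{a_1,b_1\}$. This is a nilpotent subalgebra, $1+\fj_t\subset R$, and $\psi_\eta$ is a character of $1+\fj_t$. At one end, $\fj_0=\fn_p$. At the other end,
\[
\fj_{q-1}\ =\ \fy_q\ \oplus\ \bigoplus_{i<j}\fg(b_i,b_j).
\]
Here $\fy_q$ is an ideal on which $\psi_\eta=\psi_{\xi_q}$. Since $L,L'\subset E_{q+1}$, the condition $(\mathrm S_q)$ gives $\PP_qf=0$. Hence $f[\fj_{q-1},\eta]=0$. It remains to show, for $1\le r\le q-1$, that
\begin{align}\label{descend}
f[\fj_r,\eta]=0\quad\Longrightarrow\quad f[\fj_{r-1},\eta]=0 .
\end{align}

Comparing weights, we find that $\fj_{r-1}=\fj_{r-1/2}\oplus\fs$ and $\fj_r=\fj_{r-1/2}\oplus\ft$, where
\[
\fs:=\bigoplus_{i=1}^{q-r}\fg(a_i,b_{i+r}),\qquad \ft:=\bigoplus_{i=1}^{q-r}\fg(b_{i+r},a_{i+1}).
\]
Both spaces have square zero, and both have weight $1/2$ at $t=r-1/2$. So the groups $1+\fs$ and $1+\ft$ normalize $1+\fj_{r-1/2}$ and fix its character. They lie in $R$. Consequently $f^\circ:=f[\fj_{r-1/2},\eta]$ is left invariant under their rational points.

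Let $x=(x_i)\in\fs$ be rational and let $y=(y_i)\in\ft\otimes\A$. Up to terms of weight at least $3/2$, the commutator $(1+x)^{-1}(1+y)(1+x)(1+y)^{-1}$ equals $1+yx-xy$. With $x_{q-r+1}:=0$, we have
\[
\langle x,y\rangle\ :=\ \trd\big(\eta(yx-xy)\big)\ =\ \sum_{i=1}^{q-r}\trd\big((x_{i+1}-x_i)y_i\big).
\]
This is a perfect pairing between $\fs$ and $\ft$. Under the hypothesis of (\ref{descend}),
\[
0\ =\ f[\fj_r,\eta]\big((1+x)g\big)\ =\ \int_{[\ft]}f^\circ\big((1+y)(1+x)g\big)\,dy\ =\ \int_{[\ft]}\psi(\langle x,y\rangle)\,f^\circ\big((1+y)g\big)\,dy.
\]
As $x$ varies, these are all the Fourier coefficients of the continuous function $y\mapsto f^\circ((1+y)g)$. Thus $f^\circ=0$. Since $\fj_{r-1/2}$ is an ideal of $\fj_{r-1}$, (\ref{descend}) follows.
\end{proof}

\section{Proof of Theorem \ref{Vorthm}}\label{Vorproof}

By Lem.~\ref{conv} and \ref{Pm}, the integrals (\ref{Zdef}) and (\ref{Zdual}) fold up to
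\begin{align}\label{folded}
Z=\int_{[G_m]}\PP_mU(hg)\,\varphi(h)\,\nu(h)^s\,dh,\qquad Z^\vee=\int_{[G_m]}\PP_mV_{m+1}(hg)\,\varphi(h)\,\nu(h)^s\,dh.
\end{align}
Moreover, $\PP_mU(hg)\nu(h)^\sigma$ and $\PP_mV_{m+1}(hg)\nu(h)^{-\sigma}$ are integrable in absolute value on $[G_m]$ for all large $\sigma$.

If (\ref{Vor}) holds, the two integrands in (\ref{folded}) coincide. The common integral then converges absolutely for every $s$, and $(\mathrm{FE}_m)$ follows.

Conversely, assume $(\mathrm{FE}_m)$ for $m\le r$. We prove $(\mathrm S_m)$ for $m\le r$ by induction, which suffices by Lem.~\ref{Pm}. Fix $1\le m\le r$ and assume $(\mathrm S_0),\dots,(\mathrm S_{m-1})$. Put
\[
\Omega\ :=\ \PP_mU-\PP_mV_{m+1}.
\]
Let $C_m\cong D^m$ be the group of upper unipotent matrices supported on column $m+1$. Then $Y_{m-1}=C_mY_m$. Both $C_m$ and $G_m$ normalize $Y_m$ and fix $\psi_{\xi_m}$, and their rational points leave $U$ invariant.

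\subsection{Step 1: Lines inside $E_m$}\label{step1}

We claim that $(\mathrm S_{m-1})$ alone implies
\begin{align}\label{inside}
\PP_mV_L\ =\ \PP_mU\qquad(L\subset E_m).
\end{align}
The function $f:=V_L-U$ is invariant under $Y_{m-1}(k)$. The Fourier coefficients of $c\mapsto\PP_mf(cg)$ on $[C_m]$ are indexed by row vectors $\ell\in D^m$.

The coefficient for $\ell=0$ is $f[\fy_{m-1},\xi_m](g)$. The character $\psi_{\xi_m}$ is trivial on the ideal $\fn_{E_m}$ of $\fy_{m-1}$, and $L\subset E_m\subset E_{n-1}$. So this coefficient vanishes by Lem.~\ref{cusp}.

If $\ell\ne0$, choose $\gamma\in G_m(k)$ with last row $\ell$. By (\ref{Vequiv}), the coefficient is $\PP_{m-1}(V_{\gamma L}-U)(\gamma g)$. Since $\gamma L\subset E_m$, it vanishes by $(\mathrm S_{m-1})$. This proves (\ref{inside}).

\subsection{Step 2: Mellin inversion}

Let $\beta\in C_c^\infty(0,\infty)$, and put $\widehat\beta(s):=\int_0^\infty\beta(t)t^{-s}\,dt/t$. By (\ref{folded}) and Mellin inversion,
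\[
\int_{[G_m]}\Omega(hg)\,\varphi(h)\,\beta(\nu(h))\,dh\ =\ \int_{(\sigma)}Z(s;g,\varphi)\widehat\beta(s)\,\frac{ds}{2\pi i}\ -\ \int_{(-\sigma)}Z^\vee(s;g,\varphi)\widehat\beta(s)\,\frac{ds}{2\pi i}
\]
for large $\sigma$. The function $\widehat\beta$ is entire and decays rapidly on vertical strips. So $(\mathrm{FE}_m)$ allows us to shift one contour onto the other, and
\begin{align}\label{orth}
\int_{[G_m]}\Omega(hg)\,\varphi(h)\,\beta(\nu(h))\,dh\ =\ 0
\end{align}
for all $g$, $\varphi$ and $\beta$.

\subsection{Step 3: Cuspidality of $\Omega$}\label{step3}

The function $h\mapsto\Omega(hg)$ on $\tG_m$ is left invariant under $G_m(k)$. We show that it is cuspidal. By (\ref{inside}),
\[
\Omega=\PP_mf,\qquad f:=V_1-V_{m+1}.
\]
Let $1\le a<m$. Let $\fh$ be the sum of $\fy_m$ and the space of matrices supported on the entries $(i,j)$ with $i\le a<j\le m$. The constant term of $\Omega$ along the parabolic subgroup of $G_m$ of type $(a,m-a)$ is $f[\fh,\xi_m]$.

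Suppose that this constant term is non-zero. The group $1+\fh$ fixes $K:=e_1D+e_{m+1}D$ pointwise. By Prop.~\ref{krylov}, there is $\eta\in\xi_m+\fh^\perp$ with $f_\eta\ne0$. For $i\le a$, this condition on $\eta$ says that $\eta_{ji}=0$ when $a<j\le m$ or $j\ge m+2$. In other words,
\[
\eta E_a\ \subset\ E_a+e_{m+1}D.
\]
By induction on $i$, it follows that
\[
K_i\ \subset\ E_a+e_{m+1}D+\eta e_{m+1}D+\cdots+\eta^{i-1}e_{m+1}D.
\]
Hence $\dim K_i\le a+i$. Taking $i=q(\eta)$ and using (\ref{qbound}), we get $q(\eta)\le a<m$. So $(\mathrm S_{q(\eta)})$ is available, and Prop.~\ref{exchange} gives $f_\eta=0$. This is a contradiction.

\subsection{Step 4: The remaining lines}

Fix $g$ and $\beta$, and consider the function
\[
h\ \longmapsto\ \int_0^\infty\Omega(z_thg)\,\beta(t)\,\frac{dt}{t}
\]
on $G_m(k)\backslash\tG_m^1$. It is continuous, genuine and integrable. It is cuspidal by Step 3. It satisfies the hypothesis of Lem.~\ref{L1}, by (\ref{orth}) with $h_0g$ in place of $g$. So it vanishes. As $\beta$ and $g$ are arbitrary, $\Omega=0$.

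Finally, let $L\subset E_{m+1}$ be a line not contained in $E_m$. Then $L=c\,e_{m+1}D$ for some $c\in C_m(k)$, and
\[
\PP_mV_L(g)\ =\ \PP_mV_{m+1}(c^{-1}g)\ =\ \PP_mU(c^{-1}g)\ =\ \PP_mU(g).
\]
Together with (\ref{inside}), this is $(\mathrm S_m)$. The induction is complete, and Thm.~\ref{Vorthm} is proved.

\section{Proof of Theorem \ref{mainthm}}

\subsection{Independence of the line}

We first show that each of (\ref{half}) and (\ref{coeff}) implies
\begin{align}\label{indep}
V_L\ =\ V_{L'}\qquad\text{for all lines } L, L'.
\end{align}

Assume (\ref{half}). By Sect.~\ref{Vorproof}, $(\mathrm S_q)$ holds for every $q\le n/2$. Let $L\neq L'$. By (\ref{qbound}) and Prop.~\ref{exchange}, we have $(V_L-V_{L'})_\eta=0$ for every $\eta$. Prop.~\ref{krylov} with $\fh=0$ then gives (\ref{indep}).

Assume (\ref{coeff}). Take $K=e_1D$ and $f:=\phi-V_1$. If $K_p\neq E$, then $f_\eta=0$ by Lem.~\ref{cusp} and the cuspidality of $\phi$. If $K_p=E$, define $\gamma\in R(k)$ by $\gamma e_i=\eta^{i-1}e_1$. Then $f_\eta(g)=\PP_0f(\gamma^{-1}g)=0$, since $\PP_0\phi=W=\PP_0V_1$. So $\phi=V_1$ by Prop.~\ref{krylov}. By (\ref{Vequiv}), we have $V_L=\phi$ for every $L$.

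\subsection{Conclusion}

Suppose that (\ref{indep}) holds. Then (\ref{inside}), applied to $L=E_1$, shows that $(\mathrm S_{m-1})$ implies $(\mathrm S_m)$. Hence $(\mathrm S_m)$ holds for all $m\le n-1$. By Thm.~\ref{Vorthm}, this gives (\ref{all}). The case $m=n-1$ says that $U=V_L$ for all $L$, which gives (\ref{inv}) by (\ref{Vequiv}). It also shows that $\phi=U$ in (\ref{coeff}).

Thus each of (\ref{half}) and (\ref{coeff}) implies both (\ref{all}) and (\ref{inv}). Clearly (\ref{all}) implies (\ref{half}). If (\ref{inv}) holds, then $U$ is cuspidal by Lem.~\ref{cusp} and has Whittaker coefficient $W$ by Lem.~\ref{Pm}, which is (\ref{coeff}). Moderate growth was shown in Lem.~\ref{conv}. This proves Thm.~\ref{mainthm}.

\end{document}
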